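# The configuration LP for the Santa Claus problem has integrality gap at most 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the configuration LP for restricted max-min allocation (the Santa Claus problem) has integrality gap at most 3. The best previous bounds were 53/15, due to Haxell and Szabó, and 3.4, due to Boehmer and Huang. In fact every player can be given strictly more than one third of the LP value. This also answers a question of Haxell and Szabó about instances with item values 1 and 1/3. The proof uses the topological Hall theorem. Its main new ingredient is a connectivity bound obtained by counting the tight constraints at an extreme point of a packing LP.

## 1. Introduction

An instance of the Santa Claus problem consists of a finite set $P$ of players, a finite set of items with values $v_i>0$, and a set $L_p$ of desired items for each $p\in P$. Write $v(S)=\sum_{i\in S}v_i$. An *allocation* is a family of pairwise disjoint sets $A_p\subseteq L_p$. Let $\mathrm{OPT}$ be the maximum of $\min_p v(A_p)$ over all allocations.

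A *fractional allocation* is a family of numbers $x_{p,S}\ge0$, for $p\in P$ and $S\subseteq L_p$, such that
$$
\sum_S x_{p,S}\ge1\quad\text{for every player }p,
\qquad
\sum_p\sum_{S\ni i}x_{p,S}\le1\quad\text{for every item }i.
$$
The *configuration LP* of Bansal and Sviridenko [4] with target $T$ asks for a fractional allocation supported on sets of value at least $T$. Let $T^*$ be the largest feasible target. Then $\mathrm{OPT}\le T^*$. The *integrality gap* is the supremum of $T^*/\mathrm{OPT}$ over instances with $T^*>0$.

### Previous results

The gap is at least 2 (see [7]). The successive upper bounds from 4 onwards are as follows.

| Upper bound | Reference |
|---|---|
| $4$ | Asadpour, Feige and Saberi [3] |
| $23/6\approx3.833$ | Cheng and Mao [8]; Jansen and Rohwedder [12] |
| $3.808$ | Cheng and Mao [9] |
| $53/15<3.534$ | Haxell and Szabó [11] |
| $3.4$ | Boehmer and Huang [6] |

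When all values lie in $\{1,\varepsilon\}$, Chan, Tang and Wu [7] proved an upper bound of 3. Haxell and Szabó [11] improved it except when $\varepsilon/T^*\in\{1/6,1/3\}$. They asked for an instance with values in $\{1,1/3\}$, with $T^*=1$, and with no allocation of minimum value $2/3$.

### New results

**Theorem 1.** *Let $\theta>0$. Suppose there is a fractional allocation in which every set of positive weight either contains an item of value greater than $\theta$ or has value at least $3\theta$. Then there is an allocation in which every player receives value greater than $\theta$.*

*In particular, $\mathrm{OPT}>T^*/3$ whenever $T^*>0$, so the integrality gap of the configuration LP is at most $3$.*

**Corollary 2.**

1. *For every fixed $\delta>0$, the value $\mathrm{OPT}$ can be estimated within a factor $3+\delta$ in polynomial time.*
2. *If all values lie in $\{1,1/3\}$ and $T^*=1$, then $\mathrm{OPT}\ge2/3$. Thus the instance sought in [11] does not exist.*
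3. *If all values lie in $\{1,\varepsilon\}$ with $\varepsilon<1/2$, then $T^*\le\frac{11}{4}\mathrm{OPT}$.*

As in [6, 11], the proof does not give a polynomial-time algorithm for finding the allocation.

### Method

We use the framework of Haxell and Szabó [11], which reduces the problem to a lower bound on the connectivity $\eta$ of a conflict graph. Scale the values so that $\theta=1$. We must then gain one unit of connectivity for every two units of item value that we discard. There are three steps.

* Section 3 bounds $\eta$ in terms of fractional packings of two kinds of objects: minimal sets of value greater than 1, and triples in which every pair has value greater than 1. A triple counts twice. This is the main new step.
* Section 4 shows that a configuration either admits a large packing of this kind or contains one of two small patterns.
* Section 5 shows that neither pattern occurs in a minimal counterexample. This part adapts the "cheap sequence" arguments of [11, Section 6].

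When all objects are pairs, the bound of Section 3 is the fractional matching bound for graphs of Aharoni, Berger and Meshulam [1], which Boehmer and Huang [6] brought to this problem. Our proof is not spectral. It counts tight constraints at an extreme point, a classical device in hypergraph matching (see Füredi [10]) and in iterative rounding.

We write $S+i$ and $S-i$ for $S\cup\{i\}$ and $S\setminus\{i\}$.

## 2. Preliminaries

### 2.1 Connectivity

For a finite graph $G$, let $\mathrm{Ind}(G)$ be the simplicial complex of its independent sets. Put
$$
h_k(G)=\widetilde H_{k-1}(\mathrm{Ind}(G);\mathbb Q),
\qquad
\eta(G)=\min\{k\ge0:h_k(G)\ne0\},
$$
where $\min\emptyset=\infty$. Always $\eta(G)\ge0$.

Apart from elementary homology and linear programming, the proof of Theorem 1 uses only the following known result.

**Topological Hall theorem** (Aharoni and Haxell [2]; in this homological form, Meshulam [13, 14]). *Let $V(G)$ be the disjoint union of sets $V_p$, $p\in P$. Suppose that $\eta\big(G[\bigcup_{p\in U}V_p]\big)\ge|U|$ for every $U\subseteq P$. Then $G$ has an independent set containing one vertex from each $V_p$.*

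Write $N[u]$ for the closed neighbourhood of $u$. For an edge $uw$, let $G-uw$ be $G$ with that edge deleted, and let $G*uw=G-(N[u]\cup N[w])$. The following facts are standard; see [14].

**Lemma 3.**

(a) *If $G$ has an isolated vertex, then $\eta(G)=\infty$.*

(b) *For every vertex $u$, $\ \eta(G)\ge\min\{\eta(G-u),\ \eta(G-N[u])+1\}$.*

(c) *For every edge $uw$, $\ \eta(G)\ge\min\{\eta(G-uw),\ \eta(G*uw)+1\}$.*

(d) *For every edge $uw$, $\ \eta(G-uw)\ge\min\{\eta(G),\ \eta(G*uw)+2\}$.*

(e) *Adding a nonempty clique as a new component increases $\eta$ by at least $1$.*

(f) *Let $G$ be an induced subgraph of $G^+$. Suppose some map $V(G^+)\to V(G)$ fixes $V(G)$ pointwise and sends independent sets to independent sets. Then $\eta(G)\ge\eta(G^+)$.*

*Proof.* In (a), the complex is a cone.

The independent sets containing $u$ correspond to the independent sets of $G-N[u]$. The sets that are independent in $G-uw$ but not in $G$ correspond to the independent sets of $G*uw$. Hence there are exact sequences
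$$
h_k(G-u)\to h_k(G)\to h_{k-1}(G-N[u]),
$$
$$
h_{k-1}(G*uw)\to h_k(G)\to h_k(G-uw)\to h_{k-2}(G*uw).
$$
These give (b), (c) and (d). Part (e) follows from (a) and (b) by induction on the size of the clique. In (f), $\mathrm{Ind}(G)$ is a retract of $\mathrm{Ind}(G^+)$, so $h_k(G)$ embeds in $h_k(G^+)$. ∎

### 2.2 Tests

We organize repeated applications of Lemma 3(b) as follows. To *test* a set $A=\{u_1,\dots,u_m\}$ of vertices of the current graph $H$ is to branch into these outcomes:

* *Nothing is picked.* The new graph is $H-A$.
* *The vertex $u_t$ is picked*, for some $t$. The new graph is $H-(\{u_1,\dots,u_{t-1}\}\cup N[u_t])$.

A *strategy* is a finite adaptive sequence of tests, and a *run* is one sequence of its outcomes. The vertices picked in a run are pairwise nonadjacent. Iterating Lemma 3(b) gives:

> **(T)** Suppose every run of a strategy starting from $G$ ends with a graph $H$ and a number $j$ of picks such that $\eta(H)+j\ge t$. Then $\eta(G)\ge t$.

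### 2.3 Bundles and probes

**From here to the end of Section 5, all items satisfy $0<v_i\le1$.**

A *bundle* is an inclusion-minimal set of items of value greater than 1. Every set of value greater than 1 contains a bundle, and no bundle properly contains another. Every proper subset of a bundle has value at most 1. Thus a bundle $e$ satisfies
$$
|e|\ge2,\qquad v(e)\le1+v_i\le2\quad(i\in e).
$$
If bundles $e,f$ share two items $a,b$, then $e\cup f=(e-a)\cup(f-b)$. Therefore
$$
|e\cap f|\ge2\quad\Longrightarrow\quad v(e\cup f)\le2. \tag{1}
$$

A *bundle system* is a finite set of *owners* $p$, each with a family $\mathcal E_p$ of bundles. Its *conflict graph* has a vertex $(p,e)$ for each $e\in\mathcal E_p$. Vertices $(p,e)$ and $(q,f)$ are adjacent when $p\ne q$ and $e\cap f\ne\emptyset$. We say that a vertex contains, meets or avoids a set of items if its bundle does.

Our strategies run in a conflict graph, or in a spanning subgraph of one. Each has a *protected* owner $p$, whose vertices are never tested.

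An item is *taken* if it lies in a picked vertex. To *probe* an item $z$ is to test all remaining vertices that contain $z$ and are not owned by $p$. If nothing is picked, $z$ becomes *free*. We only probe items that are not yet free or taken.

A free item is never taken later, because the only remaining vertices containing it belong to $p$. A vertex of $p$ can be removed only as a neighbour of a picked vertex. Hence:

> **(P)** If all items of a vertex of $p$ are free, then that vertex is still present and is isolated.

Every vertex removed by a probe contains an item that is free or taken after the probe.

## 3. Packings of bundles and triangles

A *triangle* is a family of three bundles of the form $\{a,b\},\{a,c\},\{b,c\}$. For an owner $p$ of a bundle system, let $S_p=\bigcup_{e\in\mathcal E_p}e$ be its *support*, and put
$$
\tau_p=\begin{cases}
0&\text{if }\mathcal E_p=\emptyset,\\
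2&\text{if }\mathcal E_p\text{ is a triangle},\\
1&\text{otherwise.}
\end{cases}
$$

**Theorem 4.** *Let $G$ be the conflict graph of a bundle system. Let the weights $y_p\ge0$ satisfy*
$$
\sum_{p:\ i\in S_p}y_p\le v_i\quad\text{for every item }i. \tag{2}
$$
*Then $2\eta(G)\ge\sum_p\tau_py_p$.*

*Proof.* Suppose not. Among all counterexamples, over all values, systems and weights, choose one with the fewest vertices. Discard the owners with empty families. At least one owner remains, since $\eta\ge0$. Put
$$
\rho_p=|S_p|-\tau_p\ge1.
$$

Every induced subgraph $H$ of $G$ is the conflict graph of a bundle system for which $y$ satisfies (2). Let $\Phi(H)$ be the value of $\sum_p\tau_py_p$ for that system, and put
$$
\mathrm{loss}(H)=\Phi(G)-\Phi(H).
$$
If $H$ retains all vertices of $p$ that avoid an item set $W$, then $\tau_p$ falls by at most $\min\{\tau_p,|S_p\cap W|\}$. So if $H$ retains all vertices of $G$ that avoid $W$, then (2) gives
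$$
\mathrm{loss}(H)\le v(W)-\sum_{p:\ S_p\subseteq W}\rho_py_p. \tag{3}
$$

Call a run starting from $G$ *successful* if its final graph $H$ has an isolated vertex, or if it has $j\ge1$ picks and $\mathrm{loss}(H)\le2j$. By Lemma 3(a) or by minimality, a successful run has $\eta(H)+j\ge\Phi(G)/2$. By (T), **no strategy has only successful runs.**

#### Step 1. Passing to an extreme point

For every vertex $u=(p,e)$, inequality (3) gives $\mathrm{loss}(G-N[u])\le v(e)\le2$. If also $\mathrm{loss}(G-u)\le0$, then minimality and Lemma 3(b) give $2\eta(G)\ge\Phi(G)$, a contradiction.

So deleting any vertex decreases $\Phi$. Consequently every $y_p$ is positive, and every $\mathcal E_p$ is either a triangle or consists of one bundle. We call the owner a *triangle* or *simple* accordingly.

If all owners are triangles, replace all item values by 1. Their pairs remain bundles, and (2) still holds.

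In either case, now replace $y$ by an extreme point of the polytope defined by $y\ge0$ and (2) that maximizes $\sum_p\tau_py_p$. We still have a counterexample with the same graph, so the new weights are positive too.

Call an item *tight* if equality holds for it in (2). Let $n$ be the number of owners. Since $y$ is an extreme point with no zero coordinate, the equations of the tight items have rank $n$. In particular, **there are at least $n$ tight items.**

Put $s_p=v(S_p)-\tau_p$. For both kinds of owner, $v(S_p-i)\le\tau_p$ whenever $i\in S_p$. Thus
$$
s_p\le v_i\quad\text{for all }i\in S_p. \tag{4}
$$

#### Step 2. Completions

Besides probes we use a second kind of test. Let $p$ be the protected owner. In the rest of this proof, $W$ denotes the current set of free or taken items.

Suppose that $S_p\subseteq W$, and that some picked vertex $(q,f)$ has $S_q\not\subseteq W$. Then $q$ is a triangle and $S_q=f+k$ for an item $k\notin W$. The *completion at $k$* tests all remaining vertices that contain $k$ and are not owned by $q$. None of these belongs to $p$.

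If a vertex is picked, then $k$ becomes taken, $v(W)$ grows by at most 2, and all removed vertices meet the new $W$. If nothing is picked, the run stops.

**Claim.** *In a run of probes and completions, a completion that picks nothing leaves an isolated vertex.*

Write $f=\{z,l\}$, where $(q,f)$ was picked by the probe or completion at $z$. Let $u=(q,\{l,k\})$. We first check that $u$ is still present.

* It was not picked, since $k\notin W$.
* It was not removed as a neighbour of a picked vertex. Such a vertex would contain $l$ and have an owner other than $q$. It would therefore be adjacent to the picked vertex $(q,f)$.
* It was not in a tested set. There was no earlier test at $k$. A test at $l$ would have preceded the picking of $(q,f)$. Had it picked nothing, it would have removed $(q,f)$ or stopped the run. Had it picked a vertex, that vertex would contain $l$ and be distinct from and nonadjacent to $(q,f)$. It would thus be $u$, which was not picked.

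The neighbours of $u$ containing $l$ were removed when $(q,f)$ was picked. Those containing $k$ were removed by the completion. So $u$ is isolated, which proves the claim.

The same proof applies if the run begins with one extra test that picks nothing and involves no vertex of $p$ or $q$.

#### Step 3. A local inequality

**Claim.** *Let $i\in S_p$ be tight. Then some owner $q\ne p$ has $i\in S_q$, and every such $q$ satisfies*
$$
y_q+\rho_py_p<s_p. \tag{5}
$$

Suppose that $q\ne p$, $i\in S_q$ and
$$
y_q+\rho_py_p\ge s_p. \tag{6}
$$
If instead $p$ is the only owner whose support contains $i$, then $y_p=v_i\ge s_p$. In that case let $q$ be a dummy owner with no vertices and $y_q=0$, so that (6) again holds. We give a strategy, with $p$ protected, all of whose runs are successful.

First test all vertices that contain $i$ and are owned by neither $p$ nor $q$. If one is picked, the loss is at most 2 by (3), and we stop.

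Otherwise put $Z=S_p-i$. Probe the items of $Z$ one at a time, skipping those already taken. Stop as soon as at least $\tau_p$ items of $Z$ are taken. Let $j$ denote the current number of picks.

*Case A: at least $\tau_p$ items of $Z$ are taken.* Then $1\le j\le\tau_p$. Put $W'=W\cup Z$. Every removed vertex meets $W'$ or was removed in the first test. We estimate the loss owner by owner.

* An owner $o\notin\{p,q\}$ retains all its vertices that avoid $W'+i$. Those owners $o$ with $i\in S_o$ have total weight $v_i-y_p-y_q$.
* The owner $q$ retains all its vertices that avoid $W'$.
* The number $\tau_p$ falls by at most $\tau_p=|Z|-(\rho_p-1)$, and $Z\subseteq S_p\cap W'$.

By (2) and (6),
$$
\begin{aligned}
\mathrm{loss}
&\le v(W')-(\rho_p-1)y_p+(v_i-y_p-y_q)\\
&\le v(W')+v_i-s_p\\
&=\tau_p+v(W'\setminus Z).
\end{aligned}
$$
Each picked bundle meets $Z$, so it contributes at most 1 to $v(W'\setminus Z)$. If $j=\tau_p$, the loss is therefore at most $2j$. Otherwise $p$ is a triangle and $j=1$. The picked bundle then contains the bundle $Z$, so it equals $Z$, and the loss is at most 2.

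*Case B: every item of $Z$ is free or taken, and fewer than $\tau_p$ are taken.* If $p$ is a triangle and both items of $Z$ are free, we stop by (P). Otherwise there have been exactly $\tau_p-1$ picks, and the free items of $Z$ together with $i$ form a bundle of $p$.

If $i$ is not yet taken, probe it. If it becomes free, we stop by (P). So assume that $i$ is taken. Because of the first test, it lies in a picked vertex of $q$. In particular $q$ is not a dummy. We now have $S_p\subseteq W$, and we claim that
$$
v(W)\le2j+s_p. \tag{7}
$$
If $i$ was probed, then $j=\tau_p$, and each pick adds at most 1 to the value outside $S_p$. So $v(W)\le v(S_p)+j=2j+s_p$. If $i$ was already taken, then $p$ is a triangle and the only pick contains two items of $S_p$. It equals that pair, so $W=S_p$ and $v(W)=2+s_p$. This proves (7).

If $S_q\not\subseteq W$, perform the completion at the missing item of $S_q$. Either it leaves an isolated vertex, or it preserves (7). So we may assume that $S_p\cup S_q\subseteq W$. Since $i\in W$, every removed vertex meets $W$. By (3), (6) and (7),
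$$
\mathrm{loss}\le2j+s_p-\rho_py_p-\rho_qy_q\le2j.
$$

All runs are successful. This contradiction proves the claim.

#### Step 4. Counting tight items

Let $i$ be tight. Let $d_i\ge2$ be the number of owners whose supports contain $i$, and let $p$ be one of them. The sums below range over the other $d_i-1$ such owners. By (5), we have $s_p>0$ and
$$
v_i=y_p+\sum_q y_q<y_p+(d_i-1)(s_p-\rho_py_p)\le(d_i-1)s_p.
$$
Together with (4), this gives
$$
d_i>1+\frac{v_i}{s_p}\ge2. \tag{8}
$$
Now apply (5) with $p$ and $q$ exchanged. It gives $\rho_qy_q<s_q-y_p\le v_i-y_p$. Divide by $\rho_q$, sum over $q$, and use $\sum_qy_q=v_i-y_p>0$. We obtain
$$
\sum_q\frac1{\rho_q}>1. \tag{9}
$$

Call an item *large* if its value exceeds $1/2$, and *small* otherwise. Each tight item distributes one token among the owners whose supports contain it. A large item divides its token equally. A small item divides it in proportion to the numbers $1/\rho_p$. Items that are not tight give nothing.

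By (9), an owner $p$ receives less than $1/(\rho_p+1)$ from each small item. By (8), it receives at most $1/3$ from each large item. We bound the total received by each kind of owner.

*A simple owner receives less than one token.* Let $r=|S_p|=\rho_p+1$. If $r=2$, each item gives less than $1/2$. Suppose that $r\ge3$, and let $i\in S_p$ be large and tight. By (4),
$$
1+s_p=v(S_p)\ge v_i+(r-1)s_p.
$$
Hence $(r-2)s_p\le1-v_i<v_i$, and (8) gives $d_i\ge r$. So each large item gives at most $1/r$, and each small item gives less than $1/r$. The bundle $S_p$ does contain a small item, because two large items already form a bundle.

*A triangle with a small item receives less than one token.* The small item gives less than $1/2$. The other two items are large, since each forms a bundle with the small one. If $i$ is one of them, then
$$
s_p\le v_i+1+\tfrac12-2\le v_i/2.
$$
If $i$ is tight, (8) gives $d_i\ge4$. So each of these two items gives at most $1/4$.

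*A triangle with three large items receives at most one token.* Equality holds only if all three items are tight and have $d_i=3$.

There are at least $n$ tokens and exactly $n$ owners. Therefore every owner is a triangle, and every item in a support is tight and has $d_i=3$.

#### Step 5. The remaining case

By Step 1, all values are now 1. The constant vector $1/3$ satisfies the equations of the tight items, and these have rank $n$. So $y_p=1/3$ for every $p$. The same rank condition shows that distinct owners have distinct supports.

Protect any owner $p$, with $S_p=\{a,b,c\}$, and probe $a$. If a vertex is picked, the loss is at most 2 and we stop. Otherwise $a$ is free. Probe $b$, and then probe $c$ unless it is already taken. If either becomes free, we stop by (P).

Otherwise $S_p\subseteq W$. Perform completions for as long as some picked vertex $(q,f)$ has $S_q\not\subseteq W$. Unless an isolated vertex appears, we end with $j\ge1$ picks, and the supports of all their owners lie in $W$.

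Every item of $W-a$ lies in a picked pair, so $|W|\le2j+1$. If $|W|\le2j$, the run is successful by (3). If $|W|=2j+1$, the picked pairs are disjoint and hence have distinct owners. Here $j=1$ is impossible, since the owner of the pick would have support $W=S_p$. So, counting $p$, at least three owners have their supports in $W$. By (3),
$$
\mathrm{loss}\le2j+1-3\cdot\tfrac13=2j.
$$
All runs are successful. This contradiction proves Theorem 4. ∎

## 4. Decomposing a set of items

Call a set of items *reducible* if it contains one of the following patterns, and *irreducible* otherwise.

* **Pattern I.** Four items of total value at most 3, any two of which form a bundle.
* **Pattern II.** A bundle $e$ with $|e|\ge3$ and an item $z\notin e$, for which there are distinct $a,b\in e$ and a set $Y\subseteq(e+z)\setminus\{a,b\}$ with
$$
v(Y)\le1,\qquad v(Y+a)>1,\qquad v(Y+b)>1.
$$

Subsets of irreducible sets are irreducible.

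A *packing in $S$* assigns nonnegative weights to bundles and triangles whose items lie in $S$. The *load* of an item is the total weight of the objects that use it, and we require the load of each $i$ to be at most $v_i$. The *size* of a packing is the total weight of its bundles plus twice the total weight of its triangles. Define
$$
\psi(S)=\min\{2,\ \max\{0,\ v(S)-1\}\}.
$$

**Lemma 5.** *Every irreducible set $S$ has a packing of size at least $\psi(S)$.*

*Proof.* We begin with a way to find Pattern II.

**Observation.** *Let $e$ be a bundle with $|e|\ge3$, partitioned as $Y_0\cup D$ with $D\ne\emptyset$. Suppose that $z\notin e$ is at least as valuable as every item of $D$, and that $v(Y_0+z)\le1$. Then $e+z$ is reducible.*

Let $b$ be a most valuable item of $D$. Then $v(e-b+z)\ge v(e)>1$. Add the items of $D-b$ to $Y_0+z$ one at a time. Let $a$ be the item that first raises the value above 1, and let $Y$ be the set just before $a$ is added. Then $v(Y)\le1<v(Y+a)\le v(Y+b)$, which is Pattern II.

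**Greedy procedure.** Let $Y,Z\subseteq S$ be disjoint. Assume that $Y\ne\emptyset$, that $v(Y)\le1$, that every item of $Y$ is at least as valuable as every item of $Z$, and that
$$
t:=v(Y\cup Z)-1>0.
$$
We assign total weight $t$ to bundles $e$ with $Y\subseteq e\subseteq Y\cup Z$, so that each $z\in Z$ has load at most $v_z$. We use induction on $|Z|$. The set $Z$ is nonempty. Let $z$ be a most valuable item of $Z$.

1. Suppose $v(Y+z)>1$. Then $Y+z$ is a bundle, since $z$ is a least valuable item in it. Give it weight $\min\{v_z,t\}$. If $t>v_z$, continue with $(Y,Z-z)$, which supplies the remaining weight $t-v_z$.
2. Suppose $v(Y+z)\le1$ and $t\le v_z$. Continue with $(Y+z,Z-z)$. The load of $z$ will be $t\le v_z$.
3. Otherwise $v(Y+z)\le1$ and $v(Y\cup(Z-z))>1$. Add the items of $Z-z$ to $Y$ in nonincreasing order of value until the value exceeds 1. This yields a bundle $Y\cup D$. We have $|D|\ge2$ because $v(Y+z)\le1$. The Observation with $Y_0=Y$ shows that $S$ is reducible, so this case does not occur.

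**The packing.** We may assume $v(S)>1$. List the items of $S$ as $z_1,z_2,\dots$ in nonincreasing order of value.

If $v(S-z_1)\le1$, apply the greedy procedure to $(\{z_1\},S-z_1)$. The total weight is $v(S)-1\le v_{z_1}$, so the result is a packing of size $v(S)-1$.

Now assume $v(S-z_1)>1$. By the Observation with $Y_0=\emptyset$ and $z=z_1$, every bundle in $S-z_1$ is a pair. Put $M=S\setminus\{z_1,z_2\}$.

*Case 1: $v(M)>1$.* Then $M$ contains a pair that is a bundle. Hence any two items of $Q=\{z_1,z_2,z_3,z_4\}$ form a bundle. Since Pattern I is absent, $v(Q)>3$.

For $i\in Q$ put $w_i=3v_i/v(Q)\le v_i$, and give the triangle on $Q-i$ weight $1-w_i$. These four weights are nonnegative and sum to 1. The load of $i$ is $w_i$. So we have a packing of size 2.

*Case 2: $v(M)\le1$.* Put
$$
\delta=1-v(M),\qquad t_1=v_{z_1}-\delta,\qquad t_2=v_{z_2}-\delta.
$$
Then $\delta\ge0$ and $t_1\ge t_2=v(S-z_1)-1>0$. Let
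$$
A=\{i\in M:\ v_i+v_{z_2}>1\}.
$$
The set $(M\setminus A)+z_2$ contains no pair that is a bundle, and hence no bundle at all. Its value is therefore at most 1, which says that $v(A)\ge t_2$. In particular $A\ne\emptyset$, so $\{z_1,z_2\}$ is a bundle.

Apply the greedy procedure to $(\{z_1\},M)$. It assigns total weight $t_1$. It meets the items of $A$ first, and each of them falls under its first case. So the pairs $\{z_1,i\}$ with $i\in A$ receive total weight $\min\{v(A),t_1\}\ge t_2$.

Move a total weight of $t_2$ from these pairs to the corresponding triangles on $\{z_1,z_2,i\}$. Then give the bundle $\{z_1,z_2\}$ weight $\delta$. The loads in $M$ are unchanged. The loads of $z_1$ and $z_2$ are $t_1+\delta=v_{z_1}$ and $t_2+\delta=v_{z_2}$. The size of this packing is
$$
t_1+t_2+\delta=v(S)-1\ge\psi(S).
$$
This proves the lemma. ∎

## 5. The connectivity bound for configurations

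**Theorem 6.** *Consider a bundle system in which $\mathcal E_p$ consists of all bundles contained in a set $L_p$. Let $G$ be its conflict graph. Let the numbers $x_{p,S}\ge0$, for $S\subseteq L_p$, satisfy $\sum_p\sum_{S\ni i}x_{p,S}\le1$ for every item $i$. Then*
$$
2\eta(G)\ge\sum_{p,S}x_{p,S}\,\psi(S).
$$

*Proof.* For a set $F$ of items, let $G_F$ be the subgraph of $G$ induced by the vertices whose bundles lie in $F$. Put
$$
\Psi(F)=\sum_{p,S}x_{p,S}\,\psi(S\cap F).
$$
Removing an item $i$ from a set lowers $\psi$ by at most $v_i$. Hence $\Psi(F\setminus W)\ge\Psi(F)-v(W)$ for every $W$.

We prove the following stronger statement.

> If $H$ is a subgraph of $G$, not necessarily induced, that contains all vertices of $G_F$, then $2\eta(H)\ge\Psi(F)$.

Choose a counterexample $(H,F)$ in which $H$ has the fewest vertices and, subject to that, the most edges. Minimality gives:

> **(M)** Suppose a subgraph $H'$ of $G$ has fewer vertices than $H$ and contains all vertices of $G_F$ that avoid $W$. Then $2\eta(H')\ge\Psi(F)-v(W)$.

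#### Step 1. We have $H=G_F$

Suppose $H$ has a vertex $u=(p,e)$ outside $G_F$. By (M),
$$
2\eta(H-u)\ge\Psi(F),\qquad 2\eta(H-N[u])\ge\Psi(F)-v(e)\ge\Psi(F)-2.
$$
Lemma 3(b) gives a contradiction. So $V(H)=V(G_F)$.

Suppose that an edge $uw$ of $G_F$, with bundles $e$ and $f$, is missing from $H$. Let $H^+$ be $H$ with this edge added. By the choice of $H$, we have $2\eta(H^+)\ge\Psi(F)$. By (M),
$$
2\eta(H^+*uw)\ge\Psi(F)-v(e\cup f)\ge\Psi(F)-4.
$$
Lemma 3(d), applied to $H^+$, gives a contradiction.

#### Step 2. Every set $L_p\cap F$ is irreducible

Suppose that $L_p\cap F$ contains a pattern, and protect $p$. Every bundle inside the pattern is a bundle of $p$ in $G_F$.

In this step, call a run *successful* if it ends with an isolated vertex, or if it has $j\ge1$ picks and all removed vertices meet one item set of value at most $2j$. By (T), (M) and Lemma 3(a), a strategy with only successful runs proves $2\eta\ge\Psi(F)$ for its starting graph.

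*Pattern I.* Let $Q$ be the set of the four items. Probe them in turn, skipping those already taken. If two become free, the run is successful by (P).

Otherwise at least three are taken. A bundle containing two items of $Q$ equals that pair, so there are $j\ge2$ picks. Each pick adds at most 1 to the value outside $Q$. If $j\ge3$, the free and taken items have value at most $3+j\le2j$. If $j=2$, one pick lies inside $Q$, so their value is at most 4.

All runs are successful, a contradiction.

*Pattern II.* Let $e,z,a,b,Y$ be as in the definition, and let $u=(p,e)$. Delete, one at a time, all edges from $u$ to vertices $(q,f)$ with $a,b\in f$. Call the resulting graph $G'$.

For each of these edges, (1) gives $v(e\cup f)\le2$. So by (M), the second term in Lemma 3(c) is at least $\Psi(F)/2$ at each deletion. To reach a contradiction it therefore suffices to show that $2\eta(G')\ge\Psi(F)$. We use the following strategy in $G'$.

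Probe the items of $Y$ in turn, and stop if a vertex is picked. In that event the free and taken items have value at most $v(Y)+1\le2$, so the run is successful.

Otherwise all of $Y$ is free. Probe $a$. If it becomes free, the run is successful by (P), because $Y+a$ contains a bundle. So assume that a vertex with bundle $f\ni a$ is picked.

* Suppose $b\notin f$. Probe $b$. If it becomes free, (P) applies to a bundle in $Y+b$. Otherwise there is a second pick, and the free and taken items have value at most
$$
v(Y)+(1+v_a)+(1+v_b)\le4.
$$
Here $v_a+v_b\le1$, because $\{a,b\}$ is a proper subset of $e$.

* Suppose $b\in f$. The picked vertex is not adjacent to $u$ in $G'$, so $u$ is still present. Test all its remaining neighbours. If nothing is picked, $u$ is isolated. Otherwise a second vertex is picked, whose bundle $g$ meets $e$. Every removed vertex meets $\{z\}\cup e\cup f\cup g$. By (1), this set has value at most
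$$
v_z+v(e\cup f)+v(g\setminus e)\le1+2+1=4.
$$

Again all runs are successful, a contradiction.

#### Step 3. Applying Theorem 4

By Step 2 and Lemma 5, for each pair $(p,S)$ we can choose a packing in $S\cap F$ of size at least $\psi(S\cap F)$.

Start with the bundle system of $G_F$, and give all its owners weight 0. For each $(p,S)$ and each bundle or triangle in the chosen packing, add a new owner whose family is that single bundle or that triangle. Call the new owner a *copy* of $p$. Its weight is $x_{p,S}$ times the weight of its object in the packing. Let $G^+$ be the conflict graph of the enlarged system.

The total weight of the owners whose supports contain $i$ is at most $\sum_p\sum_{S\ni i}x_{p,S}v_i\le v_i$. So Theorem 4 gives
$$
2\eta(G^+)\ge\Psi(F).
$$

Map each vertex $(p',e)$ of a copy $p'$ of $p$ to $(p,e)$, and fix the vertices of $G_F$. Any two vertices in an independent set have disjoint bundles or the same owner, and the map preserves both properties. By Lemma 3(f),
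$$
2\eta(G_F)\ge2\eta(G^+)\ge\Psi(F).
$$
This contradicts the choice of $H=G_F$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Scale the values so that $\theta=1$. Call an item *fat* if its value exceeds 1, and *thin* otherwise.

As in [11], let $V_p$ consist of the pairs $(p,e)$ in which $e$ is an inclusion-minimal subset of $L_p$ of value greater than 1. Such a set is either a single fat item or a bundle of thin items. Let $\Gamma$ be the graph on $\bigcup_pV_p$ that joins two vertices when their players differ and their sets intersect. An independent set with one vertex from each $V_p$ is the required allocation. We verify the hypothesis of the topological Hall theorem.

Fix $U\subseteq P$, and let $m$ be the number of fat items in $\bigcup_{p\in U}L_p$. The graph $\Gamma[\bigcup_{p\in U}V_p]$ is the disjoint union of $m$ nonempty cliques and the conflict graph $G$ of the thin bundles of the players in $U$.

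In the fractional allocation, the sets of the players in $U$ have total weight at least $|U|$. Those containing a fat item have total weight at most $m$. Every other set $S$ of positive weight consists of thin items and has $v(S)\ge3$, so $\psi(S)=2$. Applying Theorem 6 to these sets gives
$$
\eta(G)\ge|U|-m.
$$
By Lemma 3(e), $\eta\big(\Gamma[\bigcup_{p\in U}V_p]\big)\ge|U|$. The topological Hall theorem now gives the allocation.

For the last assertion of the theorem, take $\theta=T^*/3$. ∎

**Proof of Corollary 2.**

1. The value $T^*$ can be approximated within any fixed factor greater than 1 in polynomial time [4]. Now use $T^*/3\le\mathrm{OPT}\le T^*$.

2. Theorem 1 gives every player value greater than $1/3$, and hence at least $2/3$.

3. We may assume $T^*>0$. Haxell and Szabó [11, Theorem 1.2] proved that $T^*\le\frac{11}{4}\mathrm{OPT}$ for $\varepsilon<1/2$, unless
$$
\varepsilon/T^*\in[1/6,2/11)\cup[1/3,4/11).
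$$
In these remaining cases, $(3k-1)\varepsilon<T^*\le3k\varepsilon$ for some $k\in\{1,2\}$. Every set of value at least $T^*$ then contains an item of value $1>k\varepsilon$, or contains at least $3k$ items of value $\varepsilon$. Theorem 1 with $\theta=k\varepsilon$ gives
$$
\mathrm{OPT}\ge\min\{1,(k+1)\varepsilon\}.
$$
If $\mathrm{OPT}\ge(k+1)\varepsilon$, then $T^*/\mathrm{OPT}\le3k/(k+1)\le2$. If $\mathrm{OPT}\ge1$, we use the result of Bezáková and Dani [5] that $\mathrm{OPT}$ is at least the value of the assignment LP minus $\max_iv_i$. That LP has value at least $T^*$, so $T^*\le\mathrm{OPT}+1\le2\,\mathrm{OPT}$. ∎

The integrality gap therefore lies between 2 and 3. Its exact value remains open.

## References

1. R. Aharoni, E. Berger and R. Meshulam. Eigenvalues and homology of flag complexes and vector representations of graphs. *Geometric and Functional Analysis* 15 (2005), 555–566.
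2. R. Aharoni and P. Haxell. Hall's theorem for hypergraphs. *Journal of Graph Theory* 35 (2000), 83–88.
3. A. Asadpour, U. Feige and A. Saberi. Santa Claus meets hypergraph matchings. *ACM Transactions on Algorithms* 8(3) (2012), Article 24.
4. N. Bansal and M. Sviridenko. The Santa Claus problem. *Proceedings of STOC 2006*, 31–40.
5. I. Bezáková and V. Dani. Allocating indivisible goods. *SIGecom Exchanges* 5(3) (2005), 11–18.
6. K. Boehmer and C.-C. Huang. Integrality gap of 3.4 for Santa Claus: a topology-based analysis. arXiv:2611.15392 (2026).
7. T-H. H. Chan, Z. G. Tang and X. Wu. On $(1,\varepsilon)$-restricted max-min fair allocation problem. *Algorithmica* 80 (2018). arXiv:1611.08060.
8. S.-W. Cheng and Y. Mao. Integrality gap of the configuration LP for the restricted max-min fair allocation. arXiv:1807.04152 (2018).
9. S.-W. Cheng and Y. Mao. Restricted max-min allocation: approximation and integrality gap. *Proceedings of ICALP 2019*. arXiv:1905.06084.
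10. Z. Füredi. Maximum degree and fractional matchings in uniform hypergraphs. *Combinatorica* 1 (1981), 155–162.
11. P. Haxell and T. Szabó. Improved integrality gap in max-min allocation, or, topology at the North Pole. *Combinatorica* 45 (2025). Preliminary version in *SODA 2023*; arXiv:2202.01143.
12. K. Jansen and L. Rohwedder. A note on the integrality gap of the configuration LP for restricted Santa Claus. *Information Processing Letters* 164 (2020). arXiv:1807.03626.
13. R. Meshulam. The clique complex and hypergraph matching. *Combinatorica* 21 (2001), 89–94.
14. R. Meshulam. Domination numbers and homology. *Journal of Combinatorial Theory, Series A* 102 (2003), 321–330.
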